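\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Question}{Question}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hh}{\mathbf{h}}

\title[Eigenfunctions that Attain the Logarithmic Bounds]{Eigenfunctions on Hyperbolic Surfaces that Attain the Logarithmic Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\em Abstract:} The $L^p$ bounds of B\'erard, Hassell-Tacy and Huang-Sogge gain a factor $(\log r)^{-1/2}$ in negative curvature, and are known to be sharp for logarithmic quasimodes. We show that for every $2<p\leq\infty$ they are also sharp for exact eigenfunctions, in the class of closed hyperbolic surfaces with injectivity radius bounded below. For $p\geq 6$ our surfaces are expanders with injectivity radius comparable to the logarithm of the genus. They show that the logarithmic delocalization bounds in large genus are sharp as well, and that quantum ergodicity in large genus has exceptional eigenfunctions. For $p\leq 6$ the eigenfunctions put a fixed proportion of their mass on a closed geodesic. The idea is to take a logarithmic quasimode and, instead of cutting off its outgoing wave, to send that wave back with an Eisenstein series.

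\section{Introduction}\label{intro}

A basic question about the Laplacian on a closed hyperbolic surface $M$ is how strongly its eigenfunctions can concentrate. Let $||u||_2=1$ and $(\Delta+\frac14+r^2)u=0$, with spectral parameter $r\geq 2$. On any closed surface, Sogge's estimate \cite{Sogge} gives $||u||_p\lesssim r^{\mu(p)}$, where
$$\mu(p)=\frac14-\frac1{2p}\quad (2\leq p\leq 6),\qquad \mu(p)=\frac12-\frac2p\quad (6\leq p\leq\infty).$$
In negative curvature the wave equation can be followed for a time proportional to $\log r$, and this improves the estimate to
\begin{equation}\label{log bound}
||u||_p\lesssim_p \frac{r^{\mu(p)}}{\sqrt{\log r}}\qquad (2<p\leq\infty).
\end{equation}
This is due to B\'erard \cite{Berard} for $p=\infty$, to Hassell-Tacy \cite{HT} for $p>6$, and to Huang-Sogge \cite{HS} for $2<p\leq 6$. The arguments use only bounded geometry and the sign of the curvature, and in particular not the volume; see \cite{HSTZ}.

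The same logarithm appears when the genus $g$ grows. Apply the pre-trace formula to a kernel supported in a ball of radius $\inj(M)\geq 1$, so that only the identity term survives. This gives
\begin{equation}\label{inj bound}
||u||_\infty^2\lesssim \frac{r}{\inj(M)}
\end{equation}
which is at best $r/\log g$. Bounds of this strength for random surfaces were proved by Gilmore-Le Masson-Sahlsten-Thomas \cite{GLST}. Thomas \cite{Thomas} showed that a set carrying mass $\epsilon$ has area at least of order $\epsilon e^{c\epsilon\inj(M)}$, with $c$ depending on $r$. Le Masson-Sahlsten \cite{LS} proved that {\em most} eigenfunctions in a fixed spectral window equidistribute, if the surfaces have a uniform spectral gap and their injectivity radii tend to infinity.

These estimates are sharp for {\bf logarithmic quasimodes}, that is, for functions whose spectrum lies in a window of length about $1/\log r$; see \cite{HS}. Brooks \cite{Brooks} showed, by averaging a wave over a logarithmic time, that such quasimodes can even put positive mass on a closed geodesic; see also \cite{EN}. But a logarithmic window contains a great many eigenvalues, and these examples say little about any one eigenfunction.

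\begin{Question}\label{question}
Are the logarithms in (\ref{log bound}) and (\ref{inj bound}) an artifact of the method, which cannot tell eigenfunctions from quasimodes? Or are they attained by exact eigenfunctions on closed hyperbolic surfaces of bounded geometry?
\end{Question}

For regular graphs the answer is known. Ganguly-Srivastava \cite{GS} and Alon-Ganguly-Srivastava \cite{AGS} built graphs of large girth with localized eigenvectors, showing that the delocalization theorem of Brooks-Lindenstrauss \cite{BL} is essentially optimal. They glue trees along their leaves, so that an eigenvector vanishes off the trees. Unique continuation rules this out on a surface, and we know of no earlier answer to Question~\ref{question} for hyperbolic surfaces. In this paper we show that the logarithms are attained.

\begin{Theorem}\label{point}
There is $c>0$ with the following property. For all sufficiently large $N$, and all $2\leq R\leq N^{1/200}$, there is a closed hyperbolic surface $M$ of genus $g\in[N,N^2]$ with
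$$\inj(M)\geq c\log g,\qquad \lambda_1(M)\geq c,$$
a point $x_0\in M$, and a real normalized eigenfunction $u$ with spectral parameter in $[R,R+1]$, such that
$$\int_{B(x_0,t)}u^2\geq \frac{ct}{\log g}\qquad\text{for all } R^{-1}\leq t\leq\log g.$$
\end{Theorem}

\begin{Theorem}\label{scar}
For every $\ell>0$ there is $c>0$ with the following property. For all sufficiently large $R$ there is a closed hyperbolic surface $M$ with $\inj(M)\geq c$, a simple closed geodesic $\gamma\subset M$ of length $\ell+O(1/R)$, and a real normalized eigenfunction $u$ with spectral parameter in $[R,R+1]$, such that
$$\int_{\dist(\cdot,\gamma)\leq t}u^2\geq c\,\frac{\log(2t\sqrt R)}{\log R}\qquad\text{for all } R^{-1/2}\leq t\leq 1.$$
\end{Theorem}

Taking $t=R^{-1/4}$, we see that these eigenfunctions have a strong scar on $\gamma$. H\"older's inequality, on the ball of radius $R^{-1}$ and on the tube of radius $R^{-1/2}$, gives respectively
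$$||u||_p\gtrsim \frac{R^{1/2-2/p}}{\sqrt{\log g}}\qquad\text{and}\qquad ||u||_p\gtrsim\frac{R^{1/4-1/2p}}{\sqrt{\log R}}.$$
Choosing $N=R^{200}$ in Theorem~\ref{point}, we obtain

\begin{Corollary}\label{sharp}
There is $c>0$ such that, for every $2<p\leq\infty$ and every sufficiently large $R$, some closed hyperbolic surface with $\inj(M)\geq c$ has a normalized eigenfunction with spectral parameter $r\in[R,R+1]$ and $||u||_p\geq c\,r^{\mu(p)}/\sqrt{\log r}$.
\end{Corollary}

Theorem~\ref{point} also shows that (\ref{inj bound}) is sharp at all frequencies from $2$ up to a power of the genus. Now keep $R$ fixed. Then mass $\epsilon$ lies in a ball of area $g^{O(\epsilon)}$, which matches the bound of \cite{Thomas} up to the constant in the exponent. Moreover a fixed proportion of the mass lies in a ball of area $O(g^{1/2})$, although the surfaces satisfy all the hypotheses of \cite{LS}. So the word ``most" cannot be removed from that theorem.

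We stress that our surfaces vary with $R$. The sup-norm conjecture \cite{IS} and the Quantum Unique Ergodicity Conjecture \cite{RS} concern a fixed surface, and we neither prove nor disprove them. What Corollary~\ref{sharp} shows is that any improvement of (\ref{log bound}), however small, must use more than the local geometry. For $p\geq 6$, even a spectral gap and a logarithmic injectivity radius are not enough.

Intuitively, the construction begins as in \cite{Brooks}. A wave comes in, focuses at a point or lingers near a closed geodesic, and goes out again; averaging it over a time of order $\log r$ at a resonant frequency gives a quasimode. The whole error comes from cutting off the incoming and outgoing waves. To remove it we need a mirror that turns the outgoing wave into the incoming one. It must do so within a logarithmic time, or else the mass at the focus is diluted. An Eisenstein series of a congruence group is such a mirror, because its time delay is a logarithmic derivative of the completed zeta function. We therefore close up the cusps of a congruence surface, with cone points or with a thin collar, and unwrap them in a large cyclic cover.

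Several ingredients are borrowed. That eigenfunctions of degenerating surfaces approach Eisenstein series goes back to \cite{Hejhal, Wolpert, Ji}, and to \cite{GJ} for cone points; here we need a version with power savings in which the frequency and the level also grow. The comparison of a cusped metric with its compactification follows R.~Brooks \cite{Platonic}. The wave near a hyperbolic closed geodesic is that of Colin de Verdi\`ere-Parisse \cite{CP}, and random cyclic lifts of expander graphs were studied in \cite{ACKM}.

In section~\ref{construction} we construct quasimodes with polynomially small error. In section~\ref{isolation} we show that each is close to a single eigenfunction. The covers are chosen, and Theorem~\ref{point} is proved, in section~\ref{localization}. Theorem~\ref{scar} is proved in section~\ref{geodesic}.

\section{Construction of the Quasimodes}\label{construction}

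Throughout, $N$ is large, $q\equiv 11\pmod{12}$ is a prime, and
\begin{equation}\label{parameters}
q\leq 2N^{1/200},\qquad 2\leq r\leq 2N^{1/200},\qquad a\asymp N^{-1}.
\end{equation}
We write $\lambda=\frac14+r^2$ and $Y=N^{1/10}$. No attempt is made to optimize the exponents. Implied constants are absolute, except that in the collar case below they may depend on the length $\ell$ of Theorem~\ref{scar}.

\subsection{Closing the cusps}\label{closing}

Let $X=\Gamma_0(q)\backslash\mathbb H$, with hyperbolic metric $\hh_X$. By the choice of $q$ it has no elliptic points. It covers the modular surface with degree $q+1$ and has two cusps, $\infty$ and $0$. The isometric involution $\sigma(z)=1/(q\bar z)$ exchanges them. We use the coordinate $z=x+iy$ at $\infty$, and $z'=-1/(qz)$ at $0$. Both cusps have width $1$ in these coordinates, and $\sigma$ takes the point with coordinate $z$ to the point with $z'=-\bar z$. The letter $y$ denotes the height in either cusp. For $T\geq 1$ we let $X_T$ be $X$ with the two regions $y>T$ removed.

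We close the cusps in one of two ways, obtaining a compact space $O$.
\begin{itemize}
\item {\bf The cone case.} Here $a=2\pi/n$ for an integer $n$, and $m(y)=a/\sinh(ay)$. We add a cone point of order $n$ at each cusp.
\item {\bf The collar case.} Here $q=11$ and $m(y)=a/\sin(ay)$. We take $X_{\pi/2a}$ and identify its two boundary circles by $\sigma$. They become a closed curve $\gamma_0$, fixed pointwise by $\sigma$.
\end{itemize}
Define $\rho\geq0$ by $m=a\sinh\rho$ in the cone case, and by $m=a\cosh\rho$ in the collar case. Then
$$m^2|dz|^2=d\rho^2+m^2dx^2$$
has curvature $-1$, and $\rho$ is the distance to the cone point or to $\gamma_0$. In the two cases $e^{-\rho}$ equals $\tanh(ay/2)$ and $\tan(ay/2)$. So for $y\leq 4Y$,
\begin{equation}\label{near cusp}
ym(y)=1+O(a^2y^2),\qquad \rho=\log\frac{2}{ay}+O(a^2y^2).
\end{equation}

Let $\tilde\hh$ be the $\sigma$-invariant metric on $O$ equal to $\hh_X$ on $X_1$ and to $m^2|dz|^2$ for $y\geq2$. In between, we multiply the logarithm of the conformal factor $ym(y)$ by a fixed cutoff. Its curvature is $\tilde K=-1+O(a^2)$. Let $\hh=e^{2w}\tilde\hh$ be the hyperbolic metric on $O$ in the same conformal class, understood as an orbifold metric in the cone case. By uniqueness it is $\sigma$-invariant.

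\begin{Lemma}\label{metric}
We have $w=O(N^{-2})$ uniformly on $O$.
\end{Lemma}

{\em Proof:} The curvature equation is $e^{2w}=-\tilde K+\tilde\Delta w$. Evaluate it at a maximum and at a minimum of $w$. $\Box$

\vspace{.1in}

In the collar case we need waves travelling along $\gamma_0$, so we twist the Laplacian. Fix a smooth map $X\to\mathbb R/\mathbb Z$ that equals $x$ for $y\geq1$ at $\infty$, and $-x'$ for $y\geq 1$ at $0$. Such a map exists because the only homology relation between the two cusp loops is that their sum vanishes. Adding to it its composition with $\sigma$, we get a $\sigma$-invariant map $\Theta:O\to\mathbb R/\mathbb Z$, equal to $2x$ in the collar. Put
\begin{equation}\label{twist}
\kappa=a\sqrt{r^2-1/4},\qquad A=\tfrac12\kappa\,d\Theta,
\end{equation}
so that $A=\kappa\,dx$ in the collar. In the cone case put $\kappa=0$ and $A=0$.

Let $H$ and $\tilde H$ be the operators $(d+iA)^*(d+iA)$ for the metrics $\hh$ and $\tilde\hh$. They commute with $\sigma$, and $H=e^{-2w}\tilde H$. For $y\geq2$,
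\begin{equation}\label{end operator}
\tilde H=m^{-2}\left(-\partial_y^2+(-i\partial_x+\kappa)^2\right).
\end{equation}
On $X_{2Y}$, by (\ref{near cusp}) and $\kappa\lesssim r/N$, we have pointwise
\begin{equation}\label{compare}
\tilde Hf=-\left(1+O(Y^2/N^2)\right)\Delta_Xf+O\left(\frac{rY}{N}\right)\big(|\nabla f|+|f|\big).
\end{equation}
The $L^2$ norms for $\hh$ and $\tilde\hh$ agree up to a factor $1+o(1)$, and so does the norm for $\hh_X$ on $X_{2Y}$. We will not distinguish them in estimates.

\subsection{The focusing wave}\label{focusing}

For a function $f=m^{-1/2}F(\rho)$ independent of $x$, the norm is $\int|F|^2d\rho$, and the equation $\tilde Hf=\lambda f$ becomes
\begin{equation}\label{ode}
F''+(r^2-V)F=0,
\end{equation}
where
$$V=-\frac1{4\sinh^2\rho}\quad\text{(cone case)},\qquad V=\frac{r^2}{\cosh^2\rho}\quad\text{(collar case)}.$$
This equation does not involve $a$. In the collar case, (\ref{twist}) was chosen to put the energy exactly at the top of the barrier. Call a solution {\bf regular} if it is $O(\rho^{1/2})$ at $0$ in the cone case, and if $F'(0)=0$ in the collar case. The regular solutions form a one-dimensional space.

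\begin{Lemma}\label{ode lemma}
There are a number $\beta=\beta(r)$ and real solutions $F,G$ of (\ref{ode}), with $F$ regular and $FG'-F'G=r$, such that:
\begin{enumerate}
\item[(i)] For $\rho\geq1$,
$$F=\cos(r\rho+\beta)+O(re^{-2\rho}),\qquad F'=-r\sin(r\rho+\beta)+O(r^2e^{-2\rho}).$$
\item[(ii)] $|F|+|G|\lesssim r^{1/4}$ for all $\rho$, and $|F'|+|G'|\lesssim r$ for $\rho\geq1$.
\item[(iii)] In the cone case, $\int_0^tF^2\asymp t$ for $t\geq 1/(2r)$.
\item[(iv)] In the collar case, $\int_0^tF^2\asymp t+\log\big(2+\min(t,1)\sqrt r\big)$ for $t\geq\frac14r^{-1/2}$.
\end{enumerate}
\end{Lemma}

{\em Proof:} Since $V$ is integrable at infinity, we can normalize a real regular solution by $F=\cos(r\rho+\beta)+o(1)$. Let $G$ be the solution asymptotic to $\sin(r\rho+\beta)$. The Wronskian is then $r$. We will use the following fact. For a linear equation $Z''+bZ=0$ with bounded $b$, the integral of $Z^2$ over a unit interval is comparable to $Z^2+Z'^2$ at any point of that interval.

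In the cone case, the energy $e=F^2+r^{-2}F'^2$ satisfies $|e'|\leq r^{-1}|V|e$, and $r^{-1}\int_{1/r}^\infty|V|=O(1)$. So $e\asymp1$ for $\rho\geq1/r$, and the same holds for $G$. Write $F=c_0(r\sinh\rho)^{1/2}\Phi$, where $\Phi$ is the spherical function with $\Phi(0)=1$. From $(\sinh\rho\,\Phi')'=-\lambda\sinh\rho\,\Phi$ and $|\Phi|\leq 1$ we get $\frac12\leq\Phi\leq1$ and $|\Phi'|\lesssim r$ on $[0,1/r]$. Evaluating the energy at $1/r$ gives $|c_0|\asymp1$. Reduction of order then gives
\begin{equation}\label{near zero}
|F|\asymp(r\rho)^{1/2},\qquad |G|\lesssim(r\rho)^{1/2}\big(1+|\log r\rho|\big)\qquad(\rho\leq1/r).
\end{equation}
This proves (ii), and (iii) follows from the fact above in the variable $r\rho$.

In the collar case the equation is $F''+\omega^2F=0$, with $\omega=r\tanh\rho$. Put $s=\int_0^\rho\omega$ and $Z=\omega^{1/2}F$. Then
$$Z_{ss}+(1+Q)Z=0,\qquad Q=\omega^{-3/2}(\omega^{-1/2})''.$$
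We have $Q=O(r^{-2}\rho^{-4})$ for $\rho\leq1$, and $Q=O(r^{-2}e^{-2\rho})$ for $\rho\geq1$. Thus on $\rho\geq r^{-1/2}$ both $Q$ and $\int|Q|\,ds$ are bounded. There $Z^2+Z_s^2$ is comparable to its limit $r$. In particular $F^2\lesssim\coth\rho$, and $F^2+F'^2/r\asymp r^{1/2}$ at $\rho=r^{-1/2}$. The last relation persists on $[0,r^{-1/2}]$, where the equation has bounded coefficients in the variable $r^{1/2}\rho$. All of this applies to $G$ too, which proves (ii). It also gives $\int_0^tF^2\asymp 1$ for $\frac14r^{-1/2}\leq t\leq r^{-1/2}$. For larger $t$ we use $F^2d\rho=Z^2\omega^{-2}ds$, and note that $\omega$ changes by a bounded factor on unit intervals of $s$. Hence
$$\int_0^tF^2\asymp1+\int_{r^{-1/2}}^t\coth\rho\,d\rho,$$
which is (iv).

In both cases $F$ is bounded for $\rho\geq1$. So (i) follows from the identity
$$F(\rho)=\cos(r\rho+\beta)+r^{-1}\int_\rho^\infty\sin\big(r(\xi-\rho)\big)V(\xi)F(\xi)\,d\xi$$
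and its derivative. $\Box$

\vspace{.1in}

Cutting off $m^{-1/2}F$ gradually over a distance of order $\log r$ would give a logarithmic quasimode. The divergent integral of $\coth\rho$ in (iv) is the same effect that produces the scar in \cite{Brooks}.

\subsection{The returning wave}\label{returning}

Let $E(z,s)$ be the Eisenstein series of the modular group, with constant term $y^s+\varphi(s)y^{1-s}$. We use its Fourier expansion, the Maass-Selberg relation, and the spectral theorem for $X$, all from \cite{Iwaniec}. We also use the classical bounds
$$|\zeta'/\zeta(1+i\tau)|+|1/\zeta(1+i\tau)|\lesssim\log\tau\qquad(\tau\geq2)$$
from \cite[Chapter 3]{Titchmarsh}. With Stirling's formula they give $|\varphi'/\varphi(\frac12+i\tau)|\lesssim\log(2+|\tau|)$ for $|\tau|\geq1$.

By the Maass-Selberg relation, the integral of $|E(z,\frac12+i\tau)|^2$ over the part of the modular surface below height $T\geq2$ is therefore $O(\log T+\log(2+|\tau|))$. The covering map takes $X_{4Y}$ into the part below height $4qY$. Also $E(\sigma z,s)=E(qz,s)$. Hence
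\begin{equation}\label{MS}
\int_{X_{4Y}}|E(z,\tfrac12+i\tau)|^2+|E(qz,\tfrac12+i\tau)|^2\lesssim q\log N\qquad(1\leq|\tau|\leq N).
\end{equation}

Take $s=\frac12+ir$. The function $E(z,s)+E(qz,s)$ is $\sigma$-invariant, with constant term
$$(1+q^s)y^s+\varphi(s)(1+q^{1-s})y^{1-s}.$$
The two coefficients have the same modulus, which is at least $\sqrt q-1$. Let $\mathcal E$ be the multiple of this function whose constant term is $y^{1/2}\cos(r\log y+\theta)$, for a real number $\theta=\theta(r,q)$. By (\ref{MS}),
\begin{equation}\label{E norm}
||\mathcal E||_{L^2(X_{4Y})}^2\lesssim\log N.
\end{equation}
The $l$-th non-constant term in the Fourier expansion of $E(z,s)$ is $O(e^{2r}|l|\sqrt y\,K_0(2\pi|l|y))$. Since $Y$ is much larger than $r$, the non-constant part of $\mathcal E$ and its gradient are $O(e^{-Y})$ on $Y\leq y\leq2Y$.

We impose two conditions on the parameters. The first is a {\bf resonance condition}, which makes the returning wave match the incoming one:
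\begin{equation}\label{resonance}
\dist\left(r\log\frac2a+\beta+\theta,\ \pi\mathbb Z\right)\leq N^{-1/3}.
\end{equation}
The second keeps us away from the cusp forms:
\begin{equation}\label{gap}
X\text{ has no $L^2$ eigenvalue within } d:=N^{-1/50}\text{ of }\lambda.
\end{equation}
We will first choose $r$ to satisfy (\ref{gap}), and then choose $a$ to satisfy (\ref{resonance}).

\begin{Lemma}\label{choose r}
For each $2\leq R\leq N^{1/200}$, some $r\in[R+\frac13,R+\frac23]$ satisfies (\ref{gap}).
\end{Lemma}

{\em Proof:} Apart from the constants, the $L^2$ eigenfunctions of $X$ are cusp forms. Let $T=R+2$. A cusp form $f$ has mean zero on closed horocycles, so $\int|\nabla f|^2\geq (2\pi CT)^2\int|f|^2$ over the region $y\geq CT$. If its eigenvalue is at most $T^2$, it follows that half of its mass lies in $X_{CT}$, for an absolute constant $C$.

At points of $X_{CT}$ the injectivity radius is $\gtrsim1/T$. The mean value property on a ball of radius $c/T$, with Bessel's inequality, gives $\sum|f_j(z)|^2\lesssim T^2$ for an orthonormal family of such forms. Since $X$ has area $O(q)$, there are $O(qR^2)$ of them.

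As $r$ runs over the given interval, $\lambda$ runs over an interval of length $\gtrsim R$. So some $\lambda$ is at distance $\gtrsim1/(qR)\gtrsim N^{-1/100}$ from all the eigenvalues. $\Box$

\vspace{.1in}

Let $\chi$ be a $\sigma$-invariant cutoff, equal to $1$ on $X_Y$ and to $0$ off $X_{2Y}$, and given in the cusps by a fixed function of $y/Y$. Our quasimode is the $\sigma$-invariant function
$$U=\chi\mathcal E\pm(1-\chi)m^{-1/2}F,$$
where the sign is chosen in the proof below.

\begin{Proposition}\label{quasimode}
If (\ref{resonance}) holds, then
$$||U||^2\asymp\log N,\qquad ||(H-\lambda)U||\lesssim N^{-1/4}.$$
\end{Proposition}

{\em Proof:} The region $y\geq2Y$ is $\rho\leq\frac9{10}\log N+O(1)$. So the first estimate follows from (\ref{E norm}) and Lemma~\ref{ode lemma}.

On $Y\leq y\leq2Y$, Lemma~\ref{ode lemma}(i) and (\ref{near cusp}) give
$$m^{-1/2}F=y^{1/2}\left(\cos\Big(r\log y-r\log\frac2a-\beta\Big)+O(rY^2/N^2)\right).$$
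The corresponding formula holds after applying $y\partial_y$, with an extra factor $r$ in the error. By (\ref{resonance}), for one choice of sign the difference $D=\mathcal E\mp m^{-1/2}F$ satisfies
$$|D|+r^{-1}|y\partial_yD|\lesssim N^{-1/3}y^{1/2}$$
on this region, where $y^{1/2}$ has bounded $L^2$ norm. Since $m^{-1/2}F$ is an exact solution,
$$(\tilde H-\lambda)U=\chi(\tilde H-\lambda)\mathcal E+[\tilde H,\chi]D.$$
The second term has norm $O(rN^{-1/3})$.

For the first term, use (\ref{compare}), (\ref{E norm}), and the energy estimate $||\nabla\mathcal E||_{L^2(X_{2Y})}\lesssim r||\mathcal E||_{L^2(X_{4Y})}$. These bound its norm by $O(r^2YN^{-1}\sqrt{\log N})$. By Lemma~\ref{metric}, passing from $\tilde H$ to $H$ adds $O(r^2N^{-2}||U||)$. All three errors are $O(N^{-1/4})$ by (\ref{parameters}). $\Box$

\section{An Isolation Estimate}\label{isolation}

A very accurate quasimode may still be spread over many eigenfunctions with nearly equal eigenvalues. We now rule this out. Set $\delta=N^{-1/8}$, and let $\mathcal V$ be the span of the $\sigma$-invariant eigenfunctions of $H$ with eigenvalue in $[\lambda-\delta,\lambda+\delta]$.

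\begin{Proposition}\label{one dim}
If (\ref{gap}) holds and $N$ is large, then $\dim\mathcal V\leq1$.
\end{Proposition}

{\em Remark:} The end carries only one wave at frequency $r$. If $\mathcal V$ had dimension two we could cancel that wave, and what remained would be close to a cusp form of $X$.

{\em Proof:} Every $v\in\mathcal V$ satisfies
\begin{equation}\label{v quasi}
||(\tilde H-\lambda)v||\lesssim\delta||v||
\end{equation}
by Lemma~\ref{metric}. On the region $y\geq2$ write $v=v_0+v_\perp$, where $v_0$ is the mean of $v$ in $x$. By (\ref{end operator}), this decomposition commutes with $\tilde H$. By $\sigma$-invariance it is enough to estimate $v$ in one of the two cusps.

We begin with the mean. The function $F_v=m^{1/2}v_0$ satisfies
$$F_v''+(r^2-V)F_v=f,\qquad ||f||_{L^2(d\rho)}\lesssim\delta||v||,$$
on an interval $0<\rho<\log N+O(1)$. A particular solution is
$$P(\rho)=r^{-1}\int_0^\rho\big(G(\rho)F(\xi)-F(\rho)G(\xi)\big)f(\xi)\,d\xi.$$
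In the cone case, $F_v=O(\rho^{1/2})$ because $v$ is bounded, and $P=o(\rho^{1/2})$ by (\ref{near zero}). In the collar case, $F_v'(0)=0$ by $\sigma$-invariance, and $P'(0)=0$. So $F_v-P$ is a regular solution of (\ref{ode}). That is,
$$F_v=\alpha(v)F+P$$
for a linear functional $\alpha$ on $\mathcal V$.

Suppose that $\dim\mathcal V\geq2$, and take $v\in\mathcal V$ with $||v||=1$ and $\alpha(v)=0$. By Lemma~\ref{ode lemma}(ii) and Cauchy-Schwarz, $|P|\lesssim\delta\sqrt{\log N}$ everywhere, and $|P'|\lesssim r^{1/4}\delta\sqrt{\log N}$ for $\rho\geq1$. Therefore
\begin{equation}\label{mean small}
||v_0||_{L^2(y\geq Y)}+||\nabla v_0||_{L^2(Y\leq y\leq2Y)}\lesssim r^{1/4}\delta\log N\lesssim Y^{-1}.
\end{equation}

Next we treat $v_\perp$. Let $\mathcal Q(f)=||(d+iA)f||^2$. On $y\geq Y/4$ we have $m\lesssim1/Y$, and $|2\pi l+\kappa|\geq1$ for all integers $l\neq0$. So $\mathcal Q(f)\gtrsim Y^2||f||^2$ for any $f$ supported there with mean zero in $x$. For a real cutoff $\eta=\eta(y)$ supported there, integration by parts gives
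$$\mathcal Q(\eta v_\perp)-\lambda||\eta v_\perp||^2=\operatorname{Re}\langle\eta(\tilde H-\lambda)v_\perp,\eta v_\perp\rangle+\big|\big|\,|\nabla\eta|\,v_\perp\big|\big|^2.$$
Since $\lambda=o(Y^2)$, the left side is at least $\frac12\mathcal Q(\eta v_\perp)$.

First let $\eta$ rise from $0$ to $1$ on $[Y/4,Y/2]$, and equal $1$ above. The right side is $O(1)$, so $||v_\perp||_{L^2(y\geq Y/2)}\lesssim Y^{-1}$. Then let $\eta$ rise on $[Y/2,Y]$. Now the right side is $O(\delta Y^{-1}+Y^{-2})=O(Y^{-2})$. Hence
\begin{equation}\label{rest small}
||v_\perp||_{L^2(y\geq Y)}+||m^{-1}\partial_yv_\perp||_{L^2(y\geq Y)}\lesssim Y^{-1}.
\end{equation}

Regard $v'=\chi v$ as a compactly supported function on $X$. By (\ref{v quasi}), (\ref{mean small}) and (\ref{rest small}), we have $||v'||=1+o(1)$ and $||(\tilde H-\lambda)v'||\lesssim Y^{-1}$. In particular $||\nabla v'||\lesssim r$, and so (\ref{compare}) gives
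$$||(\Delta_X+\lambda)v'||\lesssim Y^{-1}.$$

Expand $v'$ by the spectral theorem on $X$. The spectrum outside $[\lambda-d,\lambda+d]$ contributes $O((Yd)^{-2})=o(1)$ to $||v'||^2$. By (\ref{gap}) there is no discrete spectrum inside this interval. The continuous spectrum inside it contributes
$$\frac1{4\pi}\sum_{\mathfrak a\in\{\infty,0\}}\int_{|\tau^2-r^2|\leq d}\big|\langle v',E_{\mathfrak a}(\cdot,\tfrac12+i\tau)\rangle\big|^2d\tau.$$
The Eisenstein series of $X$ are
$$E_\infty(z,s)=\frac{q^sE(qz,s)-E(z,s)}{q^{2s}-1},\qquad E_0(z,s)=E_\infty(\sigma z,s).$$
As $v'$ is supported in $X_{2Y}$, the integrand is $O(\log N)$ by (\ref{MS}). So this contribution is $O(d\log N)=o(1)$. Thus $||v'||=o(1)$, a contradiction. $\Box$

\begin{Corollary}\label{exact}
If (\ref{resonance}) and (\ref{gap}) hold and $N$ is large, then $H$ has an eigenfunction $v$, with eigenvalue within $N^{-1/8}$ of $\lambda$, such that
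$$||v-U||\lesssim N^{-1/8}.$$
The eigenfunction $v$ spans $\mathcal V$, and $||v||^2\asymp\log N$.
\end{Corollary}

{\em Proof:} Let $v$ be the orthogonal projection of $U$ to $\mathcal V$. Since $U$ is $\sigma$-invariant, Proposition~\ref{quasimode} gives $||v-U||\lesssim N^{-1/4}/\delta$, and so $||v||^2\asymp\log N$. By Proposition~\ref{one dim}, $v$ spans $\mathcal V$ and is an eigenfunction. $\Box$

\section{Localization and the Proof of Theorem~\ref{point}}\label{localization}

In this section we are in the cone case. Choose a prime $q\equiv11\pmod{12}$ in $[N^{1/200},2N^{1/200}]$, and choose $r$ by Lemma~\ref{choose r}. Since $r\geq2$, there is a real $n_0\in[N,5N]$ with
$$r\log(n_0/\pi)+\beta+\theta\in\pi\mathbb Z.$$
By Huxley's theorem \cite{Huxley}, there is a prime $n\in[n_0,n_0+n_0^{3/5}]$ once $N$ is large. With $a=2\pi/n$, the left side of (\ref{resonance}) is $O(rN^{-2/5})$, so (\ref{resonance}) holds.

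It remains to unwrap the cone points without creating short geodesics or small eigenvalues. The eigenfunction of Corollary~\ref{exact} lifts to every cover of $O$, so we are free to choose the cover at random.

The Farey tessellation divides $X$ into $\nu=(q+1)/3$ ideal triangles. The dual graph $\mathcal G$ is cubic, with $\nu$ vertices and $3\nu/2$ edges, and is a deformation retract of $X$. By Selberg's theorem $\lambda_1\geq3/16$, the graphs $\mathcal G$ have a spectral gap independent of $q$; see \cite[Chapter 4]{Lubotzky}. A homomorphism $\psi:\pi_1(X)\to\mathbb Z/n$ defines a cyclic cover $\mathcal G_\psi$ of $\mathcal G$.

\begin{Lemma}\label{random}
For $N$ large there is a homomorphism $\psi$ such that:
\begin{enumerate}
\item[(i)] $\psi$ is nonzero on the loop around each cusp;
\item[(ii)] $\psi$ is nonzero on every element of $\Gamma_0(q)$ with $2<|\tr|<q-2$;
\item[(iii)] $\mathcal G_\psi$ has spectral gap at least an absolute constant.
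\end{enumerate}
\end{Lemma}

{\em Proof:} Orient the edges of $\mathcal G$ and label them by independent uniform elements of $\mathbb Z/n$. Let $\psi$ add up the labels along a loop. We show that each condition holds with probability $1-o(1)$.

The loop around $\infty$ is a single edge of $\mathcal G$, and the loop around $0$ is homologous to its negative. So (i) fails with probability $1/n$.

A hyperbolic conjugacy class is represented by a closed walk in $\mathcal G$ without backtracking. Its left and right turns spell a word in $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ that uses both letters. The trace of this word is the absolute trace of the class, and exceeds the length of the walk. The walk is determined by its first edge and by the resulting matrix, which has positive entries. So there are $O(q^5)$ classes as in (ii), each given by a walk of length less than $q$.

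None of these classes is trivial in integral homology. Indeed, the lower right entry defines a homomorphism from $\Gamma_0(q)/\pm1$ to the abelian group $(\mathbb Z/q)^\times/\pm1$, and elements of its kernel have trace $\equiv\pm2\pmod q$. So each walk crosses some edge a nonzero net number of times, and this number is less than $q<n$ in absolute value. Since $n$ is prime, $\psi$ vanishes on the class with probability $1/n$. Thus (ii) fails with probability $O(q^5/n)=o(1)$.

For (iii), decompose functions on $\mathcal G_\psi$ by the characters of $\mathbb Z/n$. The trivial character gives the spectrum of $\mathcal G$. A nontrivial character gives the quadratic form $\sum_e|f(e^+)-z_ef(e^-)|^2$ on $\mathcal G$, where the $z_e$ are independent uniform $n$-th roots of unity. Suppose that this form is at most $\epsilon\nu$ for some $f$ with $\sum|f|^2=\nu$. The spectral gap of $\mathcal G$, applied to $|f|$, gives $\sum(|f|-1)^2\lesssim\epsilon\nu$. So the phase $\phi=f/|f|$, defined arbitrarily where $f=0$, satisfies
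$$\sum_e|\phi(e^+)-z_e\phi(e^-)|^2\lesssim\epsilon\nu.$$

Given a small $\tau>0$, take $\epsilon$ to be a small multiple of $\tau^2$, and round $\phi$ to a $\tau$-net of the unit circle. The rounded function satisfies $|\phi(e^+)-z_e\phi(e^-)|\leq3\tau$ on at least five sixths of the edges, that is, on at least $5\nu/4$ edges. For a given rounded function and a given edge, this has probability $O(\tau)$ when $n\geq1/\tau$. Summing over rounded functions and sets of edges, such an $f$ exists with probability at most
$$(7/\tau)^\nu\,2^{3\nu/2}\,(C\tau)^{5\nu/4}\leq2^{-\nu},$$
once $\tau$ is a small enough absolute constant. Summing over characters, (iii) fails with probability at most $n2^{-\nu}=o(1)$. $\Box$

\vspace{.1in}

Let $M$ be the cyclic cover of $X$ defined by $\psi$, with its cusps filled in. By (i) there is exactly one point over each cusp, with ramification index $n$. So $\hh$ pulls back to a smooth hyperbolic metric on $M$. Its area is $\asymp qn$, and therefore the genus $g$ lies in $[N,N^2]$.

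\begin{Proposition}\label{geometry}
We have $\inj(M)\geq\frac14\log q$ and $\lambda_1(M)\gtrsim1$.
\end{Proposition}

{\em Proof:} Suppose that $M$ has a closed geodesic of length at most $\frac12\log q$. The preimage of $\{y\geq2\}$ consists of two discs, so the geodesic passes over a point of $X_2$. By (\ref{near cusp}) and Lemma~\ref{metric}, it then stays over $X_q$, where $\hh=(1+o(1))\hh_X$. Its projection is thus a loop in $X$, based in $X_2$, of length at most $\log q$. This loop represents a nontrivial element of $\ker\psi$.

If that element is hyperbolic, its absolute trace is at most $2\sqrt q$, contrary to (ii). If it is parabolic, then by (i) it is conjugate to the $l$-th power of a cusp generator, with $|l|\geq n$. It therefore moves every lift of a point of $X_2$ a distance at least $2\operatorname{arcsinh}(n/4)>\log q$. This is again a contradiction, and the first claim follows.

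Let $M_0\subset M$ be the preimage of the part of the modular surface below height $2$. Up to a uniformly bi-Lipschitz change of metric, $M_0$ is made of congruent truncated ideal triangles, glued according to $\mathcal G_\psi$. Let $f$ be a smooth function on $M$. Apply the Poincar\'e inequality on each triangle and each adjacent pair of triangles, and apply (iii) to the averages of $f$ over the triangles. This gives a constant $\bar f$ with
$$\int_{M_0}|f-\bar f|^2\lesssim\int_{M_0}|\nabla f|^2.$$

The part of $M$ lying above modular height $1$ consists of two discs. They are given by $y>1$ at the cusp $\infty$ and by $y>1/q$ at the cusp $0$. On each, the metric is uniformly bi-Lipschitz to the pullback of $m^2|dz|^2$, which is the metric of a hyperbolic disc. So $\int|h|^2\lesssim\int|\nabla h|^2$ for every $h$ compactly supported in such a disc. Take $h$ to be $f-\bar f$ times a cutoff rising from $0$ to $1$ between modular heights $1$ and $2$. The gradient of the cutoff is bounded and supported in $M_0$. Hence
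$$\int_M|f-\bar f|^2\lesssim\int_M|\nabla f|^2+\int_{M_0}|f-\bar f|^2\lesssim\int_M|\nabla f|^2,$$
as required. $\Box$

\vspace{.1in}

{\em Proof of Theorem~\ref{point}:} Since $\log q\asymp\log N\asymp\log g$, Proposition~\ref{geometry} gives the two geometric assertions. Let $v$ be the eigenfunction of Corollary~\ref{exact}. Here $H$ is the ordinary Laplacian and $\mathcal V$ is one-dimensional, so $v$ is a constant multiple of a real function. Let $u$ be the normalized pullback of that real function to $M$. Its spectral parameter lies in $[R,R+1]$.

Let $x_0$ be the point over $\infty$, and let $R^{-1}\leq t\leq\log N$. By Lemma~\ref{metric}, $B(x_0,t)$ contains the full preimage of the set $\{\rho\leq t/2\}$ at $\infty$. On this set $U=\pm m^{-1/2}F$, so by Lemma~\ref{ode lemma}(iii) the norm of $U$ there is $\gtrsim t^{1/2}\geq N^{-1/400}$. The error $||v-U||\lesssim N^{-1/8}$ is negligible in comparison. Pulling back multiplies the mass of every set by $n$, and so
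$$\int_{B(x_0,t)}u^2\gtrsim\frac{t}{||v||^2}\asymp\frac t{\log g}.$$
The range $\log N\leq t\leq\log g\leq2\log N$ follows after halving the constant. $\Box$

\section{Scars on a Closed Geodesic}\label{geodesic}

We now prove Theorem~\ref{scar}, using the collar case. The only new point is that the twist $A$ must become trivial on a cover in which $\gamma_0$ unwraps to the prescribed length.

Put $q=11$ and $N=R^{200}$, and choose $r$ by Lemma~\ref{choose r}. Let $k=\sqrt{r^2-1/4}$, let $j$ be the integer nearest to $\ell k/4\pi$, and set
$$\ell'=4\pi j/k=\ell+O(1/R).$$
Choose a real $n_0\in[N,5N]$ with $r\log(2n_0/\ell')+\beta+\theta\in\pi\mathbb Z$. Let $n$ be an odd integer nearest to $n_0$, and put $a=\ell'/n$. The left side of (\ref{resonance}) is then $O(r/N)$, so Corollary~\ref{exact} provides an eigenfunction $v$ of $H$. By (\ref{twist}),
$$A=\frac{2\pi j}n\,d\Theta.$$

Define
$$M=\{(p,\tau)\in O\times\mathbb R/\mathbb Z:\ n\tau=\Theta(p)\}$$
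and give it the pullback of $\hh$. This is an unramified cyclic cover of $O$ of degree $n$. Since $\Theta$ has degree $2$ on $\gamma_0$ and $n$ is odd, $M$ is connected and the preimage of $\gamma_0$ is a single simple closed curve $\gamma$. The curve $\gamma_0$ is fixed by the isometry $\sigma$, so it is a geodesic, and hence so is $\gamma$. By Lemma~\ref{metric}, the length of $\gamma$ is
$$na\big(1+O(N^{-2})\big)=\ell+O(1/R).$$

A closed geodesic of $O$ that stays in the collar $\{y\geq2\}$ is an iterate of $\gamma_0$. Any other closed geodesic meets $X_2$. If its length is at most $1$ it stays in the fixed compact set $X_{10}$, where $\hh=(1+o(1))\hh_X$, so its length is bounded below. Every closed geodesic of $M$ is therefore an iterate of $\gamma$ or has length bounded below. Thus $\inj(M)\gtrsim1$.

The function $\tilde v(p,\tau)=e^{2\pi ij\tau}v(p)$ satisfies $d\tilde v=e^{2\pi ij\tau}(d+iA)v$. So it is an eigenfunction of the ordinary Laplacian on $M$, with spectral parameter in $[R,R+1]$.

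Let $R^{-1/2}\leq t\leq1$. The $t$-neighborhood of $\gamma$ contains the preimage of $\{\rho\leq t/2\}$. By Lemma~\ref{ode lemma}(iv), the squared norm of $U$ on $\{\rho\leq t/2\}$ is $\gtrsim\log(2t\sqrt R)$. By Corollary~\ref{exact} the same holds for $v$, while $||v||^2\asymp\log R$. Hence
$$\int_{\dist(\cdot,\gamma)\leq t}|\tilde v|^2\gtrsim\frac{\log(2t\sqrt R)}{\log R}\int_M|\tilde v|^2.$$

Finally, the deck transformation $\tau\mapsto\tau+1/n$ multiplies $\tilde v^2$ by $e^{4\pi ij/n}\neq1$. So $\tilde v^2$ integrates to zero over every set invariant under the deck group. On each such set, $\operatorname{Re}\tilde v$ has exactly half the mass of $\tilde v$. This applies to $M$ and to the neighborhoods of $\gamma$. We take $u$ to be $\operatorname{Re}\tilde v$, normalized, and Theorem~\ref{scar} follows. $\Box$

\begin{thebibliography}{HSTZ}

\bibitem[ACKM]{ACKM} N. Agarwal, K. Chandrasekaran, A. Kolla and V. Madan, {\em On the expansion of group-based lifts}, SIAM J. Discrete Math. 33 (2019).

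\bibitem[AGS]{AGS} N. Alon, S. Ganguly and N. Srivastava, {\em High-girth near-Ramanujan graphs with localized eigenvectors}, Israel J. Math. 246 (2021).

\bibitem[B\'e]{Berard} P. B\'erard, {\em On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).

\bibitem[BrR]{Platonic} R. Brooks, {\em Platonic surfaces}, Comment. Math. Helv. 74 (1999).

\bibitem[BrS]{Brooks} S. Brooks, {\em Logarithmic-scale quasimodes that do not equidistribute}, Int. Math. Res. Not. (2015).

\bibitem[BL]{BL} S. Brooks and E. Lindenstrauss, {\em Non-localization of eigenfunctions on large regular graphs}, Israel J. Math. 193 (2013).

\bibitem[CP]{CP} Y. Colin de Verdi\`ere and B. Parisse, {\em \'Equilibre instable en r\'egime semi-classique I}, Comm. Partial Differential Equations 19 (1994).

\bibitem[EN]{EN} S. Eswarathasan and S. Nonnenmacher, {\em Strong scarring of logarithmic quasimodes}, Ann. Inst. Fourier 67 (2017).

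\bibitem[GS]{GS} S. Ganguly and N. Srivastava, {\em On non-localization of eigenvectors of high girth graphs}, Int. Math. Res. Not. (2021).

\bibitem[GJ]{GJ} D. Garbin and J. Jorgenson, {\em Spectral asymptotics on sequences of elliptically degenerating Riemann surfaces}, Enseign. Math. 64 (2018).

\bibitem[GLST]{GLST} C. Gilmore, E. Le Masson, T. Sahlsten and J. Thomas, {\em Short geodesic loops and $L^p$ norms of eigenfunctions on large genus random surfaces}, Geom. Funct. Anal. 31 (2021).

\bibitem[HT]{HT} A. Hassell and M. Tacy, {\em Improvement of eigenfunction estimates on manifolds of nonpositive curvature}, Forum Math. 27 (2015).

\bibitem[He]{Hejhal} D. Hejhal, {\em Regular $b$-groups, degenerating Riemann surfaces, and spectral theory}, Mem. Amer. Math. Soc. 88 (1990).

\bibitem[HS]{HS} X. Huang and C. Sogge, {\em Curvature and sharp growth rates of log-quasimodes on compact manifolds}, Invent. Math. 239 (2025).

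\bibitem[HSTZ]{HSTZ} X. Huang, C. Sogge, Z. Tao and Z. Zhang, {\em Lossless Strichartz and spectral projection estimates on unbounded manifolds}, preprint (2025).

\bibitem[Hu]{Huxley} M. Huxley, {\em On the difference between consecutive primes}, Invent. Math. 15 (1972).

\bibitem[Iw]{Iwaniec} H. Iwaniec, {\em Spectral Methods of Automorphic Forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, {\em $L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[Ji]{Ji} L. Ji, {\em Spectral degeneration of hyperbolic Riemann surfaces}, J. Differential Geom. 38 (1993).

\bibitem[LS]{LS} E. Le Masson and T. Sahlsten, {\em Quantum ergodicity and Benjamini-Schramm convergence of hyperbolic surfaces}, Duke Math. J. 166 (2017).

\bibitem[Lu]{Lubotzky} A. Lubotzky, {\em Discrete Groups, Expanding Graphs and Invariant Measures}, Birkh\"auser, 1994.

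\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, {\em The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem[So]{Sogge} C. Sogge, {\em Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988).

\bibitem[Th]{Thomas} J. Thomas, {\em Delocalisation of eigenfunctions on large genus random surfaces}, Israel J. Math. 250 (2022).

\bibitem[Ti]{Titchmarsh} E. C. Titchmarsh, {\em The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford Univ. Press, 1986.

\bibitem[Wo]{Wolpert} S. Wolpert, {\em Spectral limits for hyperbolic surfaces I, II}, Invent. Math. 108 (1992).

\end{thebibliography}

\end{document}
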